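\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theo}[equation]{{\sc Theorem}}
\newtheorem{conj}[equation]{{\sc Conjecture}}
\newtheorem{lem}[equation]{{\sc Lemma}}
\newtheorem{prop}[equation]{{\sc Proposition}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{{\sc Definition}}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\hbar}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\bG}{\overline{\mathcal G}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
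\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

\title[Scarring of eigenfunctions]{Scarring of eigenfunctions in pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a closed manifold of dimension at least three which admits a metric of negative curvature. We construct on $N$ a $C^{1,1}$ metric, with sectional curvature between two negative constants and ergodic geodesic flow, for which quantum unique ergodicity fails. A sequence of \emph{exact} eigenfunctions of its Laplacian concentrates on a closed set of volume zero and puts mass at least $1-\eps$ on one closed geodesic.

Scarring is moreover typical in the $W^{2,p}$ closure of the smooth metrics with suitable negative curvature bounds. For a generic metric in this closure, \emph{every} time-reversible invariant measure is carried with weight at least $1-\eps$ by a quantum limit of eigenfunctions.
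\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether negative curvature, by itself, prevents eigenfunctions of the Laplacian from concentrating. Throughout, $N$ is a closed connected manifold of dimension $n\geq3$, and $g_0$ is a smooth metric on $N$ with sectional curvature in $[-1,0)$, for instance a hyperbolic metric. We work with the following spaces of metrics, where $b=b(n)>1$ is the constant given in \eqref{e:constants}.

\begin{defn}
For $a\geq0$, let $\cG_a$ be the set of smooth metrics $g$ on $N$ with $\frac12g_0<g<2g_0$ and sectional curvature in $(-b,-a)$. Let $\bG_a$ be its closure in the Fr\'echet space $\bigcap_{p<\infty}W^{2,p}$.
\end{defn}

This is the regularity that survives in limits of manifolds with two-sided curvature bounds \cite{Pe}. A metric $g\in\bG_a$ is $C^{1,\alpha}$ for all $\alpha<1$, and has sectional curvature in $[-b,-a]$ almost everywhere. It has a well-defined geodesic flow (Lemma \ref{l:flow}).

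By an eigenfunction we mean a real, $L^2$-normalized solution of $-\h^2\Delta_g\psi=\psi$. Its Wigner distribution is $\mu_\psi(f)=\langle\Op_\h(f)\psi,\psi\rangle$, where $f\in C_c^\infty(T^*N)$ and the quantization is fixed once and for all. A \emph{quantum limit} is a limit of such distributions as $\h\to0$. It is a probability measure on the unit cotangent bundle, invariant under the geodesic flow and under $\xi\mapsto-\xi$. We call such measures \emph{reversible}. A closed geodesic $\gamma$, run in both directions, carries a reversible measure $\delta_\gamma$.

We prove the following.

\begin{theorem*}[Theorem \ref{t:example}]
For every $\eps>0$, the manifold $N$ carries a $C^{1,1}$ metric with curvature between two negative constants and ergodic geodesic flow, which has a quantum limit $\mu\geq(1-\eps)\delta_\gamma$ for some closed geodesic $\gamma$.
\end{theorem*}

Sections \ref{s:que} and \ref{s:earlier} give the background, and Section \ref{s:results} contains the full statements.

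\subsection{The quantum unique ergodicity problem}\label{s:que}
For a smooth metric with ergodic geodesic flow, the Wigner distributions of an eigenbasis converge to Liouville measure along a subsequence of density one \cite{Sh,Ze,CdV}. In negative curvature no exceptions are expected.

\begin{conj}[Rudnick--Sarnak \cite{RS}]\label{c:que}
On a closed manifold with a smooth metric of negative sectional curvature, the only quantum limit is Liouville measure.
\end{conj}

Lindenstrauss \cite{Li} proved this for Hecke eigenfunctions on compact congruence surfaces. For general smooth metrics the known results restrict the possible limits. Anantharaman \cite{An} showed that they have positive entropy. In curvature $-1$ their entropy is at least $(n-1)/2$ by Anantharaman--Nonnenmacher \cite{AN}, so a closed geodesic carries at most half of the mass. On surfaces they have full support, by Dyatlov--Jin \cite{DJ} and Dyatlov--Jin--Nonnenmacher \cite{DJN}. See \cite{No} for a recent survey.

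\subsection{Quasimodes and known counterexamples}\label{s:earlier}
In negative curvature, scars have been constructed for approximate eigenfunctions, with an error of order $\h/|\log\h|$ in the equation. This was done on surfaces by Brooks \cite{Br} and by Eswarathasan--Nonnenmacher \cite{EN}. Our starting point is the following result in all dimensions.

\begin{theo}[Eswarathasan--Silberman \cite{ES}]\label{t:ES}
On a compact hyperbolic manifold, every invariant probability measure is a limit of Wigner distributions of quasimodes of width $O(\h/|\log\h|)$. With width $\eps\h/|\log\h|$ it still appears in such a limit, with weight at least $\eta(\eps)>0$.
\end{theo}

A window of this width contains on average about $\h^{1-n}/|\log\h|$ eigenvalues, so such quasimodes do not determine the behaviour of any one eigenfunction.

Exact eigenfunctions which fail to equidistribute are known in other chaotic systems. Hassell \cite{Ha} found them for almost every stadium billiard, and his appendix with Hillairet treats certain ergodic manifolds. These examples rely on a flat cylinder of closed orbits. For quantized toral automorphisms, Faure--Nonnenmacher--De Bi\`evre \cite{FND} obtained scars from very short quantum periods. Kelmer \cite{Ke} obtained scars for Anosov maps of higher-dimensional tori from invariant co-isotropic submanifolds. We know of no earlier example for the scalar Laplacian on a closed manifold with curvature between two negative constants.

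\subsection{Results of this paper}\label{s:results}

\begin{theo}\label{t:example}
Let $\eps>0$. There are $a>0$, a metric $g\in\bG_a$ of class $C^{1,1}$ with $\|g-g_0\|_{C^1}<\eps$, and a closed set $Z\subset N$ of volume zero, with the following properties.
\begin{enumerate}
\item The metric $g$ is smooth outside $Z$, and its Liouville measure is ergodic.
\item Some quantum limit $\mu$ of $g$ is supported over $Z$ and satisfies $\mu\geq(1-\eps)\delta_\gamma$, where $\gamma\subset Z$ is a simple closed geodesic.
\end{enumerate}
\end{theo}

The second theorem is a counterpart of Theorem \ref{t:ES} for exact eigenfunctions.

\begin{theo}\label{t:generic}
Let $\eps>0$, and let $a\geq0$ be small enough in terms of $\eps$ and $g_0$. Every $g$ in a residual subset of $\bG_a$ has the following properties.
\begin{enumerate}
\item Liouville measure is ergodic, and the spectrum of $\Delta_g$ is simple.
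\item For every reversible measure $\nu$ there is a quantum limit $\mu\geq(1-\eps)\nu$.
\end{enumerate}
\end{theo}

For $a=0$ one may let $\eps\to0$. The quantum limits of a generic metric in $\bG_0$ are therefore exactly the reversible measures.

These theorems do not disprove Conjecture \ref{c:que}, which concerns smooth metrics. Our curvature is bounded, but we do not make it continuous. They show that the conjecture fails at the regularity $C^{1,1}$, at which the geodesic vector field is still Lipschitz and Sogge's eigenfunction bounds still hold \cite{Sm}. Concentrating eigenfunctions for rougher metrics go back to Smith--Sogge \cite{SS}, but those are confined by unbounded positive curvature. For smooth metrics, Proposition \ref{p:main} shows that equidistribution cannot be uniform under negative curvature bounds and a bound on the $C^2$ norm.

\subsection{Outline of the proof and further remarks}
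In negative curvature a beam that has started to spread in some direction never refocuses. If $n\geq3$, however, a beam can expand in one transverse direction while contracting in the others. We cut such a beam into many pieces across the expanding direction. The pieces travel along different geodesic loops, and are then stacked along a contracting direction to recover the original beam. The result is an almost invariant Lagrangian manifold, whose return map is a baker's map.

The main difficulty is that cutting a wave diffracts it. We avoid this by first making the wave small along the cuts. For a time of order $|\log\h|$ we let the rays near the cuts diverge faster than the others. This lowers the amplitude there by a large power of $\h$, and needs only bounded negative curvature. We obtain a quasimode whose width is far smaller than the mean spacing of the eigenvalues. A further small change of the metric then gives an exact eigenfunction.

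Sections \ref{s:coords} and \ref{s:prelim} collect tools. Section \ref{s:bouquet} builds the loops, Section \ref{s:split} cuts the beam, and Section \ref{s:quasimode} assembles the quasimode. Section \ref{s:proofs} passes to eigenfunctions and proves the theorems.

\begin{rem}
Several ideas are borrowed. That an invariant Lagrangian of an Anosov system produces scars is Kelmer's observation \cite{Ke}. Making a horseshoe nearly lossless in low regularity recalls Bowen's horseshoe of positive measure \cite{Bo}. Lemma \ref{l:mode} is a quantitative form of Colin de Verdi\`ere's variant \cite{CdV2} of Hassell's argument. The passage from closed geodesics to all measures by Sigmund's theorem follows \cite{ES}.
\end{rem}

\begin{rem}
The construction needs two transverse directions and says nothing about surfaces. Our upper curvature bound $-a$ tends to $0$ with $\eps$.
\end{rem}

\section{Coordinates and deformations}\label{s:coords}

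Put $m=n-1$. We identify vectors with covectors using the metric at hand, and write $\pi$ for the projection to $N$. Most objects depend on a parameter $L\to\infty$, and $O(\cdot)$, $o(\cdot)$ and $\gtrsim$ refer to this limit. Norms of tensors on $N$ are computed in a fixed finite atlas.

\subsection{Tubes of constant curvature}
For $\alpha>0$, the metric
\begin{equation}\label{e:model}
G_\alpha=\frac{dt^2+|dx|^2}{1-\alpha^2|x|^2}+\frac{\alpha^2(x\cdot dx)^2}{(1-\alpha^2|x|^2)^2},\qquad (t,x)\in\R\times\R^m,\quad\alpha|x|<1,
\end{equation}
has constant curvature $-\alpha^2$. For $\alpha=1$ this is the projective model of hyperbolic space for the form $z_+z_--|x|^2$, with $(t,x)$ standing for the line through $(e^t,e^{-t},x)$. Other values of $\alpha$ follow by scaling. Geodesics correspond to planes, so the graphs $x=e^{\alpha t}u_++e^{-\alpha t}u_-$ are geodesics up to parametrization.

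The linear map $(z_+,z_-,x)\mapsto(z_+,\,z_--2u\cdot x+|u|^2z_+,\,x-z_+u)$ preserves the form. It gives an isometry of $G_\alpha$ taking the geodesic $x=B(t):=e^{\alpha t}u$ to the axis. With $F=1-2\alpha^2B\cdot x+\alpha^2|B|^2$, this isometry is
\begin{equation}\label{e:boost}
\begin{aligned}
t'&=t-\tfrac1{2\alpha}\log F=t+\alpha B\cdot x-\tfrac\alpha2|B|^2+O_4,\\
x'&=F^{-1/2}(x-B)=x-B+O_3.
\end{aligned}
\end{equation}
Here $O_k$ is a smooth function of $(x,B)$ vanishing to order $k$ at the origin. Reversing $t$ gives the formula for $B=e^{-\alpha t}u$.

\subsection{Prescribing the curvature in a thin tube}

\begin{lem}\label{l:glue}
Let $g$ and $G$ be metrics on a tube $|x|\leq r(t)$, where $\sup r=o(1)$ and $\log r$ has bounded derivatives. Suppose that each differs from $dt^2+|dx|^2$ by a tensor whose derivatives of order $k\leq2$ are at most $C_0|x|^{2-k}$, with $C_0$ independent of $L$. Then there is a metric $g'$ such that
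\begin{enumerate}
\item $g'=G$ for $|x|\leq r/L$, while $g'=g$ near $|x|=r$ and wherever $G=g$;
\item $g'-g$ is $o(1)$ in $C^1$, and its $C^2$ norm is at most $2C_0+o(1)$;
\item at each point the curvature tensor of $g'$ is within $o(1)$ of a convex combination of those of $g$ and $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $0\leq\chi\leq1$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. Put $\chi_L=\chi\big(\log(|x|/r)/\log L\big)$ and $g'=g+\chi_L(G-g)$. For $k\geq1$ we have $\partial^k\chi_L=O(|x|^{-k}/\log L)$. Hence
\[
\partial^2g'=(1-\chi_L)\partial^2g+\chi_L\partial^2G+o(1).
\]
All three metrics are Euclidean up to $o(1)$ in $C^1$. Up to $o(1)$, their curvature tensors are therefore the same linear function of their second derivatives.
\end{proof}

Call a family of metrics in $\cG_a$ \emph{tame at scale} $r_0=o(1)$ if it is bounded in $C^2$ and $\partial^kg=O(r_0^{2-k})$ for each $k\geq2$. For such a family, Lemma \ref{l:glue} applies in Fermi coordinates about any geodesic, for $r=o(r_0)$, with $C_0$ depending only on $n$. Indeed, magnify a ball of radius $r_0$ to unit size, and remove the first-order terms of the metric by a quadratic change of variables. The metric is then Euclidean up to $O(r_0^2)$ in each $C^k$, and the Fermi chart is an affine isometry up to $O(r_0^2)$. So the third derivatives of $g$ in Fermi coordinates are $O(1/r_0)$. On the axis, its second derivatives are universal linear functions of the curvature.

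\begin{lem}\label{l:straighten}
Let $x=x(t)$ be a curve in a chart in which $g$ has bounded derivatives of all orders, and let $\kappa(t)$ be its geodesic curvature vector. Let $r$ be as in Lemma \ref{l:glue}, and suppose that $\partial_t^{k+1}x=O(r^{-k})$ and $\partial_t^k\kappa=o(r^{1-k})$ for all $k\geq0$. Then the curve is a geodesic of a metric $e^{2\phi}g$ with $\partial^k\phi=o(r^{2-k})$. The function $\phi$ vanishes unless $|x-x(t)|\leq r(t)$ and $\kappa(t)\neq0$.
\end{lem}

\begin{proof}
Take $\phi=\chi(|x-x(t)|/r)\,\langle\kappa(t),x-x(t)\rangle_g$ with a cutoff $\chi$ equal to $1$ near $0$. Along the curve, $\phi=0$ and $\nabla\phi=\kappa$. The new curvature vector is $\kappa-(\nabla\phi)^\perp=0$.
\end{proof}

\subsection{A quantitative general position lemma}
Fix a smooth metric $g$, and a number $0<\iota<1$ much smaller than its injectivity radius. Let $c\colon\mathbb T\to N$ parametrize finitely many closed geodesics by arclength, so that $\mathbb T$ is a union of circles. Two parameters are \emph{remote} if they lie on different circles or are at least $\iota$ apart.

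\begin{lem}\label{l:position}
Let $Q$ be large, let $\mathbb T$ have length at most $Q$, and let $I\subset\mathbb T$ have $1$-neighbourhood $I'$. Suppose that $\dist(\dot c(t),\pm\dot c(t'))\geq1/Q$ whenever $t\in I'$ and $t'$ is remote from $t$. Then there are a metric $g'$ and closed $g'$-geodesics $c'\colon\mathbb T\to N$ such that
\begin{enumerate}
\item $g'$ is tame at scale $Q^{-5}$ and tends to $g$ in $C^2$ as $Q\to\infty$;
\item $c'=c$ outside $I'$, $\dist(c,c')=O(Q^{-20})$, and $c'-c\to0$ in $C^1$;
\item $\dist(c'(t),c'(t'))\geq Q^{-20m-2}$ whenever $t\in I$ and $t'$ is remote from $t$;
\item $g'-g$ is supported within $Q^{-5}$ of $c(I')$, and vanishes within $\frac12Q^{-5}$ of $c(t')$ whenever $t'$ is remote from all of $I'$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $t\in I'$ crowded if $c(t)$ is within $Q^{-5}$ of $c(t')$ for some remote $t'$. Cut $\mathbb T$ into $O(Q)$ short arcs. By the hypothesis on angles, the crowded times that one arc causes on another lie in an interval of length $O(Q^{-4})$. All crowded times therefore lie in $O(Q^2)$ intervals of total length $O(Q^{-2})$. So every interval of length $\iota/100$ in $I'$ contains a \emph{window}: an interval of length $Q^{-3}$ with no crowded time. Choose windows so that $I$ is covered by them and by $O(Q)$ arcs in $I'$, each of length at most $\iota/10$ and lying between consecutive windows.

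We move these arcs one at a time. Displace the initial point of an arc by a normal vector $w$ with $|w|\leq Q^{-20}$, transport its direction parallelly, and take the resulting geodesic arc. Let $s=Q^{-20m-2}$. The rest of the current curves can be covered by $O(Q/s)$ balls of radius $s$. Thus the set of $w$ for which the new arc comes within $s$ of them has measure $O(Qs^{m-1})$. This is $o(Q^{-20m})$ because $m\geq2$, so we can choose $w$ outside it.

Rejoin the arcs across each window with a cutoff, in Fermi coordinates about $c$. There $\partial_t^kx=O(Q^{-20+3k})$ and $\partial_t^k\kappa=O(Q^{-14+3k})$. Apply Lemma \ref{l:straighten} with $r=Q^{-5}/10$. Since windows contain no crowded time, the resulting conformal factors have disjoint supports, which meet no other part of the curves.
\end{proof}

\section{Semiclassical and dynamical preliminaries}\label{s:prelim}

\subsection{Smooth metrics}
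We use the following facts about a smooth negatively curved metric $g$ on $N$. See \cite{KH} for the general theory.
\begin{enumerate}
\item[(F1)] The geodesic flow is Anosov and transitive, and Liouville measure is ergodic. The measures $\delta_\gamma$ are dense among reversible measures \cite{Si}.
\item[(F2)] The topological entropy is the volume growth rate of the universal cover \cite{Ma}. In particular $h_{\rm top}(g)>\frac12h_{\rm top}(g_0)$ for $g\in\cG_a$.
\item[(F3)] A closed chain of boundedly many orbit segments, with jumps of small size $\eta$, is followed by a closed orbit with errors $O(\eta)$ in position and time. Two orbits which stay close over a time interval approach each other exponentially fast away from its ends, after a shift of time.
\item[(F4)] Let $g'$ be smooth and negatively curved. Matching geodesics with the same endpoints at infinity gives an orbit equivalence of the two flows \cite{Gr}. If $g'$ is $C^1$-close to $g$, its geodesics have small $g$-curvature, and the equivalence can be taken to be nearest-point projection. It is then close to the identity and changes speeds by a factor close to $1$. We call the image of an invariant set its \emph{continuation}.
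\item[(F5)] The metric $g$ is a $C^\infty$ limit of metrics with simple spectrum \cite{Uh}.
\end{enumerate}

\subsection{Limits of smooth metrics}

\begin{lem}\label{l:flow}
For $g\in\bG_a$ the geodesic equation has unique solutions. The flow depends continuously on $g$, locally uniformly in phase space and time.
\end{lem}

\begin{proof}
Let $g_k\in\cG_a$ tend to $g$, with geodesic fields $X_k\to X$ and flows $\varphi^k_t$. By the Jacobi equation, $\|d\varphi_t^k\|\leq e^{(1+b)|t|}$ on the unit bundle, in the Sasaki metric of $g_k$. These metrics converge, so the $\varphi^k_t$ are uniformly Lipschitz on compact sets. Let $z(t)$ be any integral curve of $X$. Differentiating $\varphi^k_{t-s}(z(s))$ in $s$ gives $\dist(z(t),\varphi_t^k(z(0)))=O(\|g-g_k\|_{C^1})$. Both claims follow.
\end{proof}

\begin{lem}\label{l:wigner}
Let $g_k\to g$ in $\bG_a$, and let $\psi_k$ be eigenfunctions of $g_k$ with $\h_k\to0$. Then every limit $\mu$ of the $\mu_{\psi_k}$ is a reversible measure for $g$.
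\end{lem}

\begin{proof}
Since $\psi_k$ is real and $\h_k\nabla\psi_k$ is bounded in $L^2$, the limit is a probability measure which is even in $\xi$. In a chart the equation reads $P_k\psi_k=0$, where
\[
P_k=-\h_k^2\,\partial_i\sqrt{\det g_k}\,g_k^{ij}\partial_j-\sqrt{\det g_k}.
\]
Let $A$ quantize a symbol with compact support over the chart. Schur's test gives $\|[A,F]\|=O(\h\|F\|_{C^1})$ for functions $F$, and also $\|[A,\h\partial]\|=O(\h)$. The quantities $\langle AP_k\psi_k,\psi_k\rangle$ and $\h_k^{-1}\langle[P_k,A]\psi_k,\psi_k\rangle$ vanish. They change by $O(\eta)$ if the coefficients of $P_k$ are replaced by fixed smooth ones at $C^1$ distance $\eta$. The usual argument \cite[Ch.~5]{Zw}, followed by $\eta\to0$, shows that $\mu$ is supported on $\{|\xi|_g=1\}$ and that $\mu(Xf)=0$ for all test functions $f$.

Finally, approximate $X$ and its flow by smooth geodesic fields $X'$ with flows $\varphi'_t$, as in Lemma \ref{l:flow}. Then $\frac d{dt}\mu(f\circ\varphi'_t)=\mu\big((X'-X)(f\circ\varphi'_t)\big)\to0$, so $\mu$ is invariant.
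\end{proof}

\begin{lem}\label{l:persist}
Suppose that all eigenfunctions in one eigenspace of $g\in\bG_a$ satisfy finitely many strict inequalities of the form $\re\mu_\psi(f)>c$ or $\|\psi\|_{L^2(Y)}<c$, with $Y\subset N$. Then every nearby metric has an eigenfunction, with nearby eigenvalue, which satisfies them.
\end{lem}

\begin{proof}
By min--max, the $j$-th eigenvalue is continuous in the metric. By Rellich's theorem, $j$-th eigenfunctions of metrics tending to $g$ have a subsequence converging in $L^2$ to an element of the corresponding eigenspace of $g$.
\end{proof}

\section{A bouquet of tubes near a closed geodesic}\label{s:bouquet}

\subsection{The main proposition}
Let $g\in\cG_a$ have a simple closed geodesic $\gamma$, of length $\ell$, with a tubular neighbourhood of curvature $-1$. This neighbourhood is a quotient of a tube in $G_1$ by a map $(t,x)\mapsto(t+\ell,Rx)$ with $R\in O(m)$. Let $u_\pm\in\R^m$ be nonzero and shorter than a hundredth of the radius of the tube. For $L\in\ell\mathbb N$ put $u_\pm^L=R^{\pm L/\ell}u_\pm$.

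We call the pair $u_\pm$ \emph{generic} if, for all large $L\in\ell\mathbb N$ and all integers $0<|k|\leq3L/\ell$, the lines spanned by
\begin{equation}\label{e:generic}
(1-e^{-k\ell}R^k)u_+^L\qquad\text{and}\qquad(1-e^{k\ell}R^k)u_-^L
\end{equation}
make an angle of at least $L^{-3}$. The matrices here have bounded inverses and bounded condition numbers. For fixed $u_+$, each pair $(L,k)$ therefore excludes a proportion $O(L^{-3})$ of the vectors $u_-$. By the Borel--Cantelli lemma, almost every $u_-$ gives a generic pair.

\begin{defn}
Let $h_*>0$. With $g$ and $\gamma$ as above, let $K$ be a compact invariant subset of the unit bundle on which the flow is transitive, with topological entropy greater than $h_*$. The triple $(g,\gamma,K)$ is \emph{$h_*$-prepared} if $K$ contains the rays $x=e^tu_+$ $(t\leq0)$ and $x=e^{-t}u_-$ $(t\geq0)$, run with $t$ increasing, for a generic pair $u_\pm$.
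\end{defn}

\begin{prop}\label{p:main}
Given $\eps,h_*>0$, there is $a_0>0$ such that the following holds for $0\leq a\leq a_0$. Let $(g,\gamma,K)$ be $h_*$-prepared, with $g\in\cG_a$, and let $\cW\supset\pi(K)$ be open. Then there are metrics $g_L\in\cG_a$, and eigenspaces of $-\Delta_{g_L}$ with eigenvalues tending to infinity, such that
\begin{enumerate}
\item $g_L\to g$ in $\bG_a$, the difference $g_L-g$ is supported in $\cW$, and $\|g_L-g\|_{C^2}$ is bounded by a constant depending only on $(N,g_0)$;
\item for any eigenfunctions $\psi_L$ in these eigenspaces, $\|\psi_L\|_{L^2(N\setminus\cW)}\to0$, and every limit of the $\mu_{\psi_L}$ is at least $(1-\eps)\delta_\gamma$.
\end{enumerate}
\end{prop}

The proof ends in Section \ref{s:flux}. It uses the constants
\begin{equation}\label{e:constants}
P=3n+8,\qquad P'=2P+n+10,\qquad\Lambda=100P',\qquad b=(\Lambda+3)^2,
\end{equation}
a small number $\theta>0$, and the parameters
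\begin{equation}\label{e:parameters}
\lambda=\frac\theta{10m},\quad\delta=e^{-2L},\quad d=e^{\theta L},\quad\Sigma=d^{10},\quad\tau=\frac L4,\quad T=\frac{3\theta L}{h_*}.
\end{equation}

\begin{rem}\label{r:order}
The choices are made in this order.
\begin{itemize}
\item The constants \eqref{e:constants} depend only on $n$.
\item Exponents $C$ in expressions $d^{\pm C}$ depend only on $n$ and $h_*$. They may change from line to line.
\item We take $\theta\leq\eps h_*/18$, and small in terms of these exponents.
\item We set $a_0=\lambda^2/4$.
\item Finally $L\to\infty$ in $\ell\mathbb N$. Implied multiplicative constants may depend on everything except $L$.
\end{itemize}
The metric will be changed in finitely many steps. Each step is either $o(1)$ in $C^2$, or applies Lemma \ref{l:glue} on disjoint tubes of total volume $o(1)$. In the second case $C_0$ depends only on $n$, and $G$ has curvature in $[-(\Lambda+2)^2,-\lambda^2/2]$ up to $o(1)$. The curvature of $g$ lies in a compact subinterval of $(-b,-a)$. All the resulting metrics therefore lie in $\cG_a$ for large $L$. Every change is made inside $\cW$, so part (1) of Proposition \ref{p:main} will hold.
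\end{rem}

The aim of this section is the following. Write $e_1,\dots,e_m$ for the standard basis of $\R^m$.

\begin{prop}\label{p:bouquet}
After changes as in Remark \ref{r:order}, the set $\cW$ contains embedded tubes
\[
\cT=\{|t|\leq\tau,\ |x|\leq\delta d^{15}\},\qquad
\cT_j=\{\tau-5\leq t\leq T_j-\tau+5,\ |x|\leq\delta d^6\},
\]
where $j\in\Z$, $|j|\leq d^2$ and $2L\leq T_j\leq3L$. In each of them the metric is $G_\lambda$, and the following hold.
\begin{enumerate}
\item The $\cT_j$ are disjoint, and meet $\cT$ only at their ends.
\item The axis of $\cT_j$ leaves $\cT$ along $x=j\Sigma\delta e^{\lambda t}e_1$. There the coordinates of $\cT_j$ are obtained from those of $\cT$ by \eqref{e:boost}.
\item The axis re-enters $\cT$ along $x=j\Sigma\delta e^{-\lambda t}e_2$. There, for some $R_j\in O(m)$, the functions $(t-T_j,R_jx)$ on $\cT_j$ are obtained from the coordinates of $\cT$ by the time reverse of \eqref{e:boost}.
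\item The tube $\cT$ lies within $o(1)$ of $\gamma$. So does each $\cT_j$, apart from a $t$-interval of length $2T$ away from its ends.
\end{enumerate}
\end{prop}

\subsection{A spiral and its loops}
Let $\sigma$ be the geodesic
\[
x=e^{t-L}u_+^L+e^{-t-L}u_-^L,
\]
parametrized by arclength from the point $t=0$. It stays in the hyperbolic neighbourhood of $\gamma$ for $|t|\leq L+1$, at distance $O(e^{|t|-L})$ from $\gamma$. For $|t|\leq L+\sqrt L$ it follows the orbits of the two rays up to $o(1)$, so $\dot\sigma(t)$ is within $o(1)$ of $K$. We claim that
\begin{equation}\label{e:spiral}
\dist(\sigma(t),\sigma(t'))\gtrsim L^{-3}e^{|t|-L}\qquad\text{if }|t|,|t'|\leq L\text{ and }|t-t'|\geq\iota.
\end{equation}
Indeed, a close approach is an approach of the lift of $\sigma$ to its $k$-th translate, with $0<|k|\leq3L/\ell$. Both are graphs of bounded slope there. Their difference is the combination of the two vectors \eqref{e:generic} with coefficients $e^{t-L}$ and $e^{-t-L}$. Genericity gives \eqref{e:spiral}.

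Fix a small $\eta>0$. For large $L$, the set $K$ contains a $(T,\eta)$-separated set with at least $e^{h_*T}=d^3$ elements. By transitivity, we can join each of the corresponding orbit segments to both ends of $\sigma|_{[-L-\sqrt L,\,L+\sqrt L]}$ by segments in $K$ of bounded length, with jumps much smaller than $\eta$. Close up these chains using (F3). For a fixed proportion of them, the lengths of the two connecting segments agree up to an error much smaller than $\eta$.

We thus obtain closed geodesics $c_j\subset\cW$, $|j|\leq d^2$, of length $2L+T+O(\sqrt L)$. Parametrize them so that $c_j(0)$ projects to $\sigma(0)$. For $i\neq j$ we have $\dist(\dot c_i(t),\dot c_j(t))\geq\eta/2$ at some time in $[L,L+2T]$, and also at some time in $[-L-2T,-L]$.

For the rest of this section, $(t,x)$ are coordinates with axis $\sigma$ in which $g=G_1$. By (F3), for $|t|\leq L+1$ the geodesic $c_j$ is a graph
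\begin{equation}\label{e:cj}
x=e^{t-L}z_j^++e^{-t-L}z_j^-,\qquad z_j^\pm=O(e^{-c\sqrt L}),
\end{equation}
for some $c>0$. Over times up to $10T$ the flow expands distances by at most $d^C$. Comparing $c_i$ and $c_j$ at the times $\pm L$, we find
\begin{equation}\label{e:zsep}
|z_i^\pm-z_j^\pm|\geq d^{-C}\qquad(i\neq j).
\end{equation}
It follows from \eqref{e:spiral}--\eqref{e:zsep} that remote parameters satisfy
\begin{equation}\label{e:possep}
\dist(c_i(t),c_j(t'))\geq d^{-C}e^{|t|-L}\qquad\text{if }L/2\leq|t|\leq L,\ |t'|\leq L.
\end{equation}

Let $I$ be the set of parameters outside $(-L+1,L-1)$ on all the circles. We check the hypothesis of Lemma \ref{l:position}. Let $t\in I'$, let $t'$ be remote from it, and put $s=\dist(\dot c_i(t),\pm\dot c_j(t'))$. Flow both vectors backwards, letting the parameter of $c_i$ run through $[L-3T,L-3]$. The geodesic $c_j$ spends less than $2T$ consecutive units of time outside $[-L,L]$. So at some moment both parameters lie in $[-L,L]$, and the two vectors are then within $sd^C$.

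In this range $\dot c_i$ and $\dot c_j$ both point roughly along $\gamma$. For the minus sign we therefore get $sd^C\gtrsim1$. For the plus sign the parameters are still remote, and \eqref{e:possep} applies. In both cases $s\geq d^{-C}$.

Apply Lemma \ref{l:position} with $Q=d^C$ and $C$ large, and keep the name $c_j$ for the new geodesics. Remote parameters, not both in $[-L/2,L/2]$, now give points at distance at least $d^{-C}e^{-L/2}$. By \eqref{e:spiral}, the tube
\begin{equation}\label{e:junction}
|t|\leq L/2+3,\qquad|x|\leq r(t):=L^{-4}e^{-L}\cosh t
\end{equation}
is embedded. It meets the $c_j$ only in the graphs \eqref{e:cj}, and its metric is still $G_1$.

\subsection{Lining up the loops}
We change the metric in \eqref{e:junction} so that the loops are evenly spaced along a line near its middle. We describe the half $t\geq0$. The other half is the same, with $-t$, $z_j^-$ and $e_2$ in place of $t$, $z_j^+$ and $e_1$.

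There are $O(d^4)$ differences in \eqref{e:zsep}. We can therefore choose an orthonormal basis $f_1,\dots,f_m$ with
\[
f_1\cdot e_1\geq\tfrac12,\qquad|f_2\cdot(z_i^+-z_j^+)|\geq d^{-C}\quad(i\neq j).
\]
Let $Y(t)$ equal $\log\delta+\lambda t$ for $t\leq\tau$ and $t-L$ for $t\geq L/2$. In between, let $Y'$ increase in bounded time from $\lambda$ to a value in $[5,7]$, stay constant, and then decrease to $1$ in bounded time, with $|Y''|\leq\frac12$ throughout. Fix $\beta\in C_c^\infty(0.3,0.45)$ with $|\beta'|\leq1$ which changes sign once and satisfies $\beta(0.34)>0>\beta(0.41)$. In the basis $(f_i)$, put
\[
\mathsf J(t)=e^{Y(t)}\diag\big(e^{L\beta(t/L)},1,\dots,1\big).
\]
Then $\lambda^2\leq\mathsf J''\mathsf J^{-1}\leq100$. Let $\alpha(t)\in[\lambda,1]$ have bounded derivatives, and equal $\lambda$ for $t\leq\tau$ and $1$ for $t\geq L/2$. Set
\[
G=G_{\alpha(t)}+\big\langle(\mathsf J''\mathsf J^{-1}-\alpha^2)x,x\big\rangle\,dt^2.
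\]
On the axis, the curvature operator of $G$ is $-\mathsf J''\mathsf J^{-1}$ on $\partial_t\wedge\R^m$ and $-\alpha^2$ on $\bigwedge^2\R^m$. Also $G=G_\lambda$ for $t\leq\tau$, and $G=G_1$ for $t\geq L/2$. Insert $G$ into \eqref{e:junction} by Lemma \ref{l:glue}.

Now consider the curves $x_j(t)=\mathsf J(t)z_j(t)$, where $z_j(t)$ starts at $j\Sigma e_1$ and changes only twice. On $[0.34L,0.34L+1]$, its coordinates along $f_2,\dots,f_m$ move to those of $z_j^+$. On $[0.41L,0.41L+1]$, its coordinate along $f_1$ does the same. Finally, on $[L/2,L/2+1]$ we switch on the term $e^{-t-L}z_j^-$, so that the curve continues as $c_j$. These curves have three properties.

First, they lie well inside the region $|x|\leq r/L$ where the metric is $G$. Indeed, $\|\mathsf J\|\leq e^{-L/10}e^{t-L}$ and $z_j=O(d^{12})$ for $t\leq0.45L$, and the bound in \eqref{e:cj} applies afterwards.

Second, they are separated. Before $\beta$ changes sign, the largest entry of $\mathsf J$ is the first, and the first coordinates of the $z_j$ differ by at least $\Sigma/2$. Afterwards the largest entry is the second, and the second coordinates differ by at least $d^{-C}$. So the curves are at least $10r_1(t)$ apart, where $r_1=\delta d^8+d^{-C}\operatorname{tr}\mathsf J$ with $C$ large.

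Third, they are almost geodesics. The geodesic equation of $G$ is $x''=\mathsf J''\mathsf J^{-1}x$ up to cubic terms. A coordinate of $z_j$ moves only while the corresponding entry of $\mathsf J$ is $O(e^{-c'L}\|\mathsf J\|)$, with $c'>0$ absolute. So, after decreasing $c'$, the geodesic curvature and its derivatives are $O(d^Ce^{-c'L}\|\mathsf J\|)=o(r_1)$. The curvature vanishes for $t\leq\tau$ and for $t\geq L/2+1$.

Apply Lemma \ref{l:straighten} with radius $r_1$, and do the same for $t\leq0$. We obtain a metric, tame at scale $\delta d^8$, with geodesic arcs which leave $\cT$ and re-enter it as in Proposition \ref{p:bouquet}. Remote points of these arcs are at distance $\gtrsim\delta d^8$. Apply Lemma \ref{l:glue} in Fermi coordinates about each arc, with radius $\delta d^7$ and with $G$ the Fermi form of the metric of curvature $-\lambda^2$. Nothing changes inside $\cT$, where the curvature is already $-\lambda^2$. This produces the tubes $\cT_j$. Property (4) holds because $c_j(t)$ is within $o(1)$ of $\gamma$ for $|t|\leq L-\sqrt L$. Proposition \ref{p:bouquet} is proved.\qed

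\section{Splitting and transporting a wave packet}\label{s:split}

Put $p=P'/\theta$, so that $d^{-2p}=\delta^{P'}$. Fix a probability density $\rho(x)=c(1+x^2/c_1^2)^{-p}$ on $\R$, with $c_1$ so large that $\rho\leq\frac14$. Write $\rho_w(x)=w^{-1}\rho(x/w)$ for the profile of width $w$. All derivatives of $\log\rho$ of positive order are bounded. The weights
\[
q_j=\int_{j-1/2}^{j+1/2}\rho_d(\xi)\,d\xi\qquad(j\in\Z)
\]
therefore satisfy $\rho_d(\xi)=(1+o(1))q_j$ for $|\xi-j|\leq2$, uniformly in $j$.

\subsection{Splitting}
The next lemma cuts one wide profile into many narrow ones. The quantity bounded in (1) will be minus a sectional curvature. It is essential that its upper bound does not depend on $\theta$.

\begin{lem}\label{l:split}
There are a constant $c_0>0$ and, for large $L$, smooth functions $v$ and $\varrho>0$ on $[0,\tau]\times\R$ with $\partial_t\varrho+\partial_x(v\varrho)=0$, which have the following properties. Write $U=\partial_xv$ and $\cD_t=\partial_t+v\partial_x$.
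\begin{enumerate}
\item $v(t,0)=0$, and $v=\lambda x$ for $t\leq1$ and for $t\geq\tau-5$. Moreover $U=O(1)$ and
\[
\lambda^2/2\leq\cD_tU+U^2\leq(\Lambda+2)^2.
\]
\item For $t\leq1$ we have $\varrho=\rho_{c_0de^{\lambda t}}$. For $t\geq\tau-5$, $|j|\leq d^2$ and $|e^{-\lambda t}x-j\Sigma|\leq\Sigma/4$,
\[
\varrho=q_j\,\rho_{e^{\lambda t}}(x-j\Sigma e^{\lambda t}).
\]
\item $\varrho=O(1)$ everywhere, and $\varrho=O(d^{-2p})$ for $|x|\geq e^{\lambda t}d^2\Sigma$. The latter bound also holds if $t\geq\tau-5$ and $|e^{-\lambda t}x-j\Sigma|\geq d$ for all $|j|\leq d^2$.
\item For $|x|\leq d^{15}$, the derivatives of $U$ and $\log\varrho$ of order $k\geq1$ are $O(d^{15k})$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: matching final and initial positions.} Let $0\leq\chi\leq1$ be even, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-\frac34,\frac34)$. Put
\[
\rho_{\rm out}(y)=\sum_{j\in\Z}q_j\,\rho(y-j\Sigma)\,\chi(y/\Sigma-j).
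\]
Its logarithm has bounded derivatives, and its integral is at most $1$. Define $\Phi\colon\R\to\R$ by $\Phi(0)=0$ and $\rho_d(\Phi)\Phi'=\rho_{\rm out}$.

For $j\geq0$, the mass of $\rho_{\rm out}$ on $[0,(j+\frac12)\Sigma]$ equals the mass of $\rho_d$ on $[0,j+\frac12]$ up to $O(\Sigma^{1-2p})$. For $j\leq2d^2$ this error is $o(q_j)$, since $q_j\gtrsim d^{-1-2p}$. Hence $\Phi((j+\frac12)\Sigma)=j+\frac12+o(1)$ in this range, and $\Phi$ is odd. For $|y|\leq1.9\,d^2\Sigma$ it follows that
\[
\Sigma^{-2p}\lesssim\Phi'(y)\leq1,
\]
and that $\log\Phi'=\log\rho_{\rm out}-\log\rho_d(\Phi)$ has bounded derivatives. Set
\[
\omega(y)=-\frac1\Lambda\,\chi\Big(\frac y{2.5\,d^2\Sigma}\Big)\log\Phi'(y),\qquad f=e^{-\Lambda\omega},\qquad\xi(y)=\int_0^yf.
\]
Then $\xi=\Phi$ for $|y|\leq1.25\,d^2\Sigma$. The function $\omega$ has bounded derivatives, and $0\leq\omega\leq L/5+O(1)$ by the choice of $\Lambda$.

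\emph{Step 2: the flow.} Let $\upsilon$ be smooth, equal to $\Lambda$ on $(-\infty,0]$ and to $0$ near $+\infty$, with $-\lambda^2/2\leq\upsilon'\leq0$. Put $\Theta(z)=\exp(-\int_z^\infty\upsilon)$. Thus $\Theta(z)=\Theta(0)e^{\Lambda z}$ for $z\leq0$, and $\Theta=1$ near $+\infty$. Let $\zeta(t)$ equal $-1$ for $t\leq1$ and $t-3$ for $t\geq3$, with $0\leq\zeta''\leq1$. These three functions do not depend on $L$.

Define trajectories $x(t,y)$, labelled by $y\in\R$, and a density by
\[
J(t,y)=e^{\lambda t}\,\Theta\big(\zeta(t)-\omega(y)\big),\qquad x(t,y)=\int_0^yJ(t,y')\,dy',\qquad\varrho=\rho_d(\xi)\frac fJ.
\]
Let $v$ be their velocity. The continuity equation holds because $\varrho J$ does not depend on $t$. The operator $\cD_t$ is differentiation at fixed $y$, so
\[
U=\cD_t\log J=\lambda+\zeta'\,\upsilon(\zeta-\omega).
\]
For $t\leq3$ we have $\cD_tU=\Lambda\zeta''\in[0,\Lambda]$. For $t\geq3$ we have $\cD_tU=\upsilon'\in[-\lambda^2/2,0]$. For $t\leq1$ we have $J=c_0e^{\lambda t}f$ with $c_0=\Theta(-1)$. For $t\geq\tau-5$ we have $J=e^{\lambda t}$, by the bound on $\omega$. This proves (1) and (2).

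We have $f/J=O(1)$ and $|x|\leq e^{\lambda t}|y|$. Also $\rho_d(\xi)=O(d^{-2p})$ for $|y|\geq(d^2-1)\Sigma$. Together with the formula for $\rho_{\rm out}$, this gives (3).

\emph{Step 3: derivatives.} Put $z=\zeta(t)-\omega(y)$. Both $U$ and $\log(f/J)$ are functions of $(t,z)$ with bounded derivatives, and they do not depend on $z$ when $z\leq0$. Where $z\geq0$ we have $J\geq\Theta(0)$, and $\log J$ has bounded derivatives in $(t,y)$. Since $\partial_x=J^{-1}\partial_y$, every nonempty product of the operators $\partial_x$ and $\cD_t$ takes these two functions to bounded functions. The same is true of $\xi$, because $\cD_t\xi=0$ and $\partial_x\xi=f/J$. Hence it is true of $\log\varrho$.

Such products take $v$ to $O(1+|x|)$, because $\cD_t^kv=\int_0^y\partial_t^{k+1}J\,dy'$. Writing $\partial_t=\cD_t-v\partial_x$ now gives (4).
\end{proof}

\subsection{Rotating and rescaling}
Along each loop we must undo the holonomy and adjust the widths. Let $D=\diag(1,-1,\dots,-1)$.

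\begin{lem}\label{l:linear}
Let $R\in SO(m)$, let $0\leq s_1,s_2\leq2\theta L$, and let $M_0$ be a positive diagonal matrix. On any interval of length at least $L$ there is a path $M(t)$ of invertible matrices such that
\begin{enumerate}
\item $M=e^{\lambda tD}M_0$ near the left end;
\item $M=R\,e^{\lambda tD}\diag(e^{s_1},e^{-s_2},\dots,e^{-s_2})M_0$ near the right end;
\item $H=M'M^{-1}$ is symmetric, is bounded with all its derivatives, and satisfies $\lambda^2/2\leq H'+H^2\leq1$;
\item up to a left factor which is bounded together with its inverse, $M$ is diagonal with monotone entries.
\end{enumerate}
\end{lem}

\begin{proof}
Write $E_{ik}$ for the matrix units and fix $i\geq2$. For a compactly supported function $\beta$, put $\vartheta=\lambda\beta-\beta'/2$ and
\[
M=\mathsf R(t)\,(1+\beta E_{1i})\,e^{\lambda tD}M_0,\qquad\mathsf R'=\vartheta\,\mathsf R\,(E_{1i}-E_{i1}),\qquad\mathsf R\in SO(m).
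\]
Then $\mathsf R^{-1}H\mathsf R=\lambda D-\vartheta(E_{1i}+E_{i1})$ is symmetric. The matrix $\mathsf R$ turns through the angle $\lambda\int\beta$ in the plane of $e_1$ and $e_i$. Any angle is obtained with $\beta$ of the form $L^{-1}\beta_0(t/L)$, and then $H'+H^2=\lambda^2+O(1/L)$.

Every element of $SO(m)$ is a product of boundedly many such rotations, so we can reach $R$ on the first half of the interval. On the second half, increase the exponents $\lambda t$ by $s_1$ and $s_2$, using a monotone function of $t/L$. The rates stay between $\lambda$ and $\frac12$, and their derivatives are $O(1/L)$.
\end{proof}

\section{A quasimode of polynomially small width}\label{s:quasimode}

From now on $\h=\delta^3$. In the charts $\cT$ and $\cT_j$, we write $F=\tO(\delta^s)$ if the derivatives of $F$ of each order $k\geq0$ in the variables $(t,x/\delta)$ are $O(\delta^sd^{C_k})$, with $C_k$ as in Remark \ref{r:order}. For tensors this refers to the components in $(t,x)$. By \eqref{e:boost} the notion is the same in overlapping charts. The number of derivatives we use depends only on $n$. A tensor which is $\tO(\delta^3)$ is $o(1)$ in $C^2$.

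\subsection{The ansatz in each tube}
Define widths
\[
w_1=c_0d\,\delta,\qquad w_i=(c_0d)^{\frac{m+1-i}{m-1}}\,\delta\quad(2\leq i\leq m+1).
\]
Thus $w_2=w_1$ and $w_{m+1}=\delta$. In each tube we define a velocity field $\mathbf v(t,x)\in\R^m$ and a density transported by it.

In $\cT$, with $v$ from Lemma \ref{l:split}, put
\[
\mathbf v=\begin{cases}
\big(\delta v(t,x_1/\delta),\,-\lambda x_2,\,-\lambda x_3,\dots,-\lambda x_m\big),&t\geq0,\\
\big(\lambda x_1,\,-\delta v(-t,x_2/\delta),\,-\lambda x_3,\dots,-\lambda x_m\big),&t\leq0.
\end{cases}
\]
Both formulas give $\lambda Dx$ for $|t|\leq1$. The density is the one equal to $\prod_{i\leq m}\rho_{w_i}(x_i)$ at $t=0$. By Lemma \ref{l:split}, it is split along $x_1$ for $t>0$ and assembled along $x_2$ for $t<0$. Near the outgoing and incoming ends of the axis of $\cT_j$ it is $q_j$ times a product of profiles. Apart from the factor $e^{\lambda tD}$, their widths are respectively
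\begin{equation}\label{e:widths}
(\delta,w_2,w_3,\dots,w_m)\qquad\text{and}\qquad(w_1,\delta,w_3,\dots,w_m).
\end{equation}

In $\cT_j$, apply Lemma \ref{l:linear} on $[\tau+1,T_j-\tau-1]$ with
\[
M_0=\diag(\delta,w_2,\dots,w_m),\qquad s_1=\log(c_0d)-\lambda T_j,\qquad s_2=\frac{\log(c_0d)}{m-1}-\lambda T_j.
\]
The numbers $s_1,s_2$ are admissible by \eqref{e:parameters}. Choose $R\in SO(m)$ so that $R_jR$ fixes $e_1$, sends $e_i$ to $e_{i+1}$ for $2\leq i<m$, and sends $e_m$ to $\pm e_2$. Extend $M$ to the ends of $\cT_j$ by the formulas in the lemma. Put $\mathbf v=H(t)x$, and take the density
\begin{equation}\label{e:labels}
q_j\,|\det\partial_x\boldsymbol\xi|\prod_{i=1}^m\rho(\xi_i),\qquad\boldsymbol\xi=M(t)^{-1}x.
\end{equation}
The labels $\boldsymbol\xi=(\xi_1,\dots,\xi_m)$ are constant along $\partial_t+\mathbf v$. The widths at the two ends are exactly those in \eqref{e:widths}, and the sign $\pm$ is immaterial because $\rho$ is even. The singular values of $M$ lie between constant multiples of $\delta$ and $\delta d$.

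In each tube $\mathbf v=\nabla_xS$ for a function $S$ with $S(t,0)=0$. Put $W=\partial_tS+\frac12|\mathbf v|^2$. Then $\mathbf v=\tO(\delta)$, and $S$ and $W$ are $\tO(\delta^2)$. The function $W$ vanishes to second order on the axis, and
\[
\nabla_x^2W=(\partial_t+\mathbf v\cdot\nabla_x)\nabla_x\mathbf v+(\nabla_x\mathbf v)^2.
\]
By Lemmas \ref{l:split} and \ref{l:linear}, this matrix lies between $\lambda^2/2$ and $(\Lambda+2)^2$. Consider the metric
\[
G=G_\lambda+(2W-\lambda^2|x|^2)\,dt^2.
\]
Up to $o(1)$, its curvature operator is $-\nabla_x^2W$ on $\partial_t\wedge\R^m$ and $-\lambda^2$ on $\bigwedge^2\R^m$. It equals $G_\lambda$ near the ends of the tubes, where they overlap. Derivatives in $t$ cost only powers of $d$, so Lemma \ref{l:glue} applies. It gives a metric $g_2$ on $N$ which equals $G$ for $|x|\leq\delta d^{14}$ in $\cT$ and for $|x|\leq\delta d^5$ in each $\cT_j$.

Put $\cS=t+S$, and let $V$ be the multiple of $\partial_t+\mathbf v$ with $d\cS(V)=1$. In these regions
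\[
g_2(V,\cdot)=\frac{(1+2\partial_tS+|\mathbf v|^2)\,dt+\mathbf v\cdot dx}{1+\partial_tS+|\mathbf v|^2}+\tO(\delta^3).
\]
Therefore
\begin{equation}\label{e:defect}
\mathbf e:=d\cS-g_2(V,\cdot)=\tO(\delta^3).
\end{equation}
We call the density times $(\partial_t+\mathbf v)\,|dt\,dx|$ the \emph{current}. It is a divergence-free vector density, a notion which does not involve the metric.

\subsection{Matching the tubes}
Let $\Omega$ be the union of the set $\{|t|<\tau-4,\ |x|<\delta d^{13}\}$ in $\cT$ and the sets $\Omega_j=\{|x|<\delta d^4\}$ in $\cT_j$.

Near the outgoing end of $\Omega_j$ we have two sets of data. Write $(t,x)$ for the coordinates of $\cT$ and $(t',x')$ for those of $\cT_j$. The vector $B=j\Sigma\delta e^{\lambda t}e_1$ satisfies $DB=B$, so \eqref{e:boost} gives
\[
t'+\tfrac\lambda2\langle Dx',x'\rangle=t+\tfrac\lambda2\langle Dx,x\rangle+\tO(\delta^4).
\]
Thus the two phases differ by $\tO(\delta^4)$. Both currents are pullbacks of $q_j\prod\rho(\xi_i)\,d\boldsymbol\xi$ by a label map. The two label maps are $M(t)^{-1}(x-B)$ and $M(t')^{-1}x'$, and they differ by $\tO(\delta^2)$.

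Interpolate the phases and the label maps with a cutoff on $\tau-3\leq t\leq\tau-2$, and define the current by the same pullback. It remains exactly divergence-free. Its direction $\partial_t+\mathbf v$ changes by $\tO(\delta^3)$, because $M=\tO(\delta)$. So \eqref{e:defect} still holds.

The incoming end is treated in the same way, except that there the phases also differ by the constant $T_j$. In the middle of $\cT_j$, add to $\cS$ a smooth step function of $t$, of size $O(\h)$, which makes this constant a multiple of $2\pi\h$. Since $\h=\delta^3$, this preserves \eqref{e:defect}.

We now have on $\Omega$ a phase $\cS$ with values in $\R/2\pi\h\Z$, a field $V$ with $d\cS(V)=1$, and a divergence-free current $A_2^2\,V\,d\mathrm{vol}_{g_2}$ with $A_2>0$. By Lemma \ref{l:split}(4), the derivatives of $\log A_2$ in $(t,x/\delta)$ are $\tO(1)$. By Lemma \ref{l:split}(3) and the decay of $\rho$,
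\[
A_2^2=O(\delta^{-m}d^{-2p})=O(\delta^{2P+10})\qquad\text{near }\partial\Omega.
\]
Composing fixed cutoffs with $\log A_2/\log\delta$, we obtain $\chi_0,\chi_1\in C_c^\infty(\Omega;[0,1])$, both $\tO(1)$, such that
\begin{itemize}
\item $\chi_0=1$ where $A_2\geq\delta^{P+1}$, and $\chi_0=0$ where $A_2\leq\delta^{P+2}$;
\item $\chi_1=1$ where $A_2\geq\delta^{P+3}$, and $\chi_1=0$ where $A_2\leq\delta^{P+4}$.
\end{itemize}

\subsection{Absorbing the errors into the metric}

\begin{prop}\label{p:quasimode}
There are a metric $g_4=g_2+\tO(\delta^3)$, equal to $g_2$ outside $\Omega$, and a function $\Psi$ supported in $\operatorname{supp}\chi_0$, with
\[
\|\Psi\|_{L^2}\gtrsim1,\qquad\|(-\h^2\Delta_{g_4}-1)\Psi\|_{L^2}=O(\delta^P).
\]
\end{prop}

\begin{proof}
Put
\begin{equation}\label{e:g3}
g_3=g_2+\chi_1\big(\mathbf e\otimes d\cS+d\cS\otimes\mathbf e-\mathbf e(V)\,d\cS\otimes d\cS\big).
\end{equation}
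Where $\chi_1=1$ we have $g_3(V,\cdot)=d\cS$. So for $g_3$ we have $V=\nabla\cS$ and $|\nabla\cS|=1$ there. Write the current as $A^2V\,d\mathrm{vol}_{g_3}$. Then $A=A_2(1+\tO(\delta^3))$ and $\dv(A^2V)=0$. The eikonal and transport equations thus hold exactly. On $\{\chi_1=1\}$, the function $\Psi_0=Ae^{i\cS/\h}$ satisfies
\[
-\h^2\Delta_{g_3}\Psi_0=(1-\mathcal Q)\Psi_0,\qquad\mathcal Q=\h^2\Delta_{g_3}A/A=\tO(\delta^4).
\]

We remove $\mathcal Q$ by a conformal change $g_4=e^{2\phi}g_3$. With $F_\phi=e^{(n-2)\phi/2}$, we have
\[
-\h^2\Delta_{g_4}(\Psi_0/F_\phi)=e^{-2\phi}\big(1-\mathcal Q+\h^2\Delta_{g_3}F_\phi/F_\phi\big)\,\Psi_0/F_\phi.
\]
Set $\phi_0=0$ and
\[
\phi_{k+1}=\tfrac12\log\big(1-\chi_1\mathcal Q+\h^2\Delta_{g_3}F_{\phi_k}/F_{\phi_k}\big).
\]
These functions are supported in $\operatorname{supp}\chi_1$. The operator $\h^2\Delta_{g_3}$ takes $\tO(\delta^s)$ to $\tO(\delta^{s+4})$, so $\phi_{k+1}-\phi_k=\tO(\delta^{4k+4})$ by induction.

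Take $\phi=\phi_P$ and $\Psi=\chi_0\Psi_0/F_\phi$. The relative error in the equation for $\Psi_0/F_\phi$ is $O(\delta^{P+1})$. The commutator with $\chi_0$ contributes $O(\delta^{P+1})$, because $A=O(\delta^{P+1})$ on $\operatorname{supp}d\chi_0$. Finally $1\lesssim\|\Psi\|^2\lesssim L$, since the flux of the current through $\{t=0\}$ is $1+o(1)$ and the loops have length $O(L)$.
\end{proof}

\section{Exact eigenfunctions and the proofs of the theorems}\label{s:proofs}

\subsection{From the quasimode to an eigenspace}

\begin{lem}\label{l:mode}
Put $\beta=1-\chi_1$. For some $s\in[0,\delta^3]$, the metric $g_L=e^{2s\beta}g_4$ has the following property. The operator $-\h^2\Delta_{g_L}$ has an eigenvalue $E=1+o(1)$, all of whose eigenfunctions satisfy
\begin{equation}\label{e:outside}
\int_{N\setminus\Omega}\big(\psi^2+\h^2|\nabla\psi|^2\big)\leq\delta^3.
\end{equation}
\end{lem}

\begin{proof}
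The eigenvalues form analytic branches $E(s)$, with analytic orthonormal eigenfunctions \cite[Ch.~VII]{Ka}. Integration by parts gives
\begin{equation}\label{e:parts}
\h^2\int\beta|\nabla\psi|^2=E\int\beta\psi^2+\frac{\h^2}2\int\psi^2\Delta\beta,
\end{equation}
and the last term is $O(\delta^4d^C)$. Differentiating the Rayleigh quotient, we get
\begin{equation}\label{e:hadamard}
E'=(n-2)\h^2\int\beta|\nabla\psi|^2-nE\int\beta\psi^2=-2E\int\beta\psi^2+O(\delta^4d^C).
\end{equation}
In particular $E'=O(E)$. By min--max and Weyl's law for $g_0$, only $O(\h^{-n})=O(\delta^{-3n})$ branches meet $[\frac12,2]$.

Since $\beta$ vanishes near $\operatorname{supp}\Psi$, Proposition \ref{p:quasimode} holds for every $s$. So for every $s$, some branch is within $O(\delta^P)$ of $1$. One branch must then have this property at two values of $s$ which are $\gtrsim\delta^{3+3n}$ apart. By the mean value theorem it has $E'=O(\delta^{P-3-3n})=O(\delta^5)$ somewhere, and so $|E'|\leq\delta^4$ on an interval.

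Choose $s$ in this interval so that every branch through $(s,E(s))$ coincides identically with $E$. This excludes only finitely many values. Then \eqref{e:hadamard} holds, with the same $E'$, for every eigenfunction in the eigenspace. Hence $\int\beta\psi^2=O(\delta^4d^C)$, and \eqref{e:parts} gives \eqref{e:outside}.
\end{proof}

\subsection{Proof of Proposition \ref{p:main}}\label{s:flux}
We take the metrics and eigenspaces of Lemma \ref{l:mode}. Part (1) holds by Remark \ref{r:order}, and $\Omega\subset\cW$. It remains to locate the mass of an eigenfunction $\psi$ inside $\Omega$. We show that it is evenly spread along each tube.

For any vector field $X$, the Rellich identity reads
\begin{equation}\label{e:rellich}
\h^2\int\langle\nabla_{\nabla\psi}X,\nabla\psi\rangle=\frac{\h^2}4\int\psi^2\,\Delta\dv X.
\end{equation}
Work either in $\cT$, or in the part $\tau-3<t<T_j-\tau+3$ of $\cT_j$. Let $\chi(x)$ be a cutoff equal to $1$ for $|x|\leq\delta d^{13}$, respectively $|x|\leq\delta d^4$, and supported in twice that radius. It equals $1$ on the part of $\Omega$ in the chart. On its support the metric is Euclidean up to $\tO(\delta^2)$.

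Let $F(t)$ have compact support in the chart, and let $F$ and its derivatives be $O(L)$. Apply \eqref{e:rellich} to $X=\chi F\partial_t$ and to $X=\chi F'\,x\cdot\partial_x$. The right side is $O(\delta^4d^C)$. By \eqref{e:outside}, the complement of $\Omega$ contributes $O(\delta^2d^C)$ to the left side. The Christoffel symbols are $\tO(\delta)$, so we obtain
\[
\h^2\int\chi F'\,|\partial_t\psi|^2=O(\delta d^C),\qquad\h^2\int\chi F'\,|\partial_x\psi|^2=O(\delta d^C).
\]
Add these and use \eqref{e:parts} with $\chi F'$ in place of $\beta$. This gives $\int\chi F'\psi^2=O(\delta d^C)$.

Fix a bump function $F_0\geq0$ of integral $1$ supported in $(\tau-2,\tau-1)$. Let $\mathfrak f$ and $\mathfrak f_j$ be the values of $\int\chi F_0\psi^2$ in $\cT$ and in $\cT_j$. Let $F_1(t)$ have compact support in the chart and be bounded with its derivatives. Taking $F'=F_1-F_0\int F_1\,dt$ gives
\[
\int\chi F_1\psi^2=\mathfrak f\int F_1\,dt+O(\delta d^C)
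\]
in $\cT$, and the same with $\mathfrak f_j$ in $\cT_j$.

The tube $\cT$ has length $L/2$ and $\psi$ is normalized, so $\mathfrak f\leq3/L$. By \eqref{e:boost} and \eqref{e:outside} we have $\sum_j\mathfrak f_j=\mathfrak f+O(\delta d^C)$. By Proposition \ref{p:bouquet}(4), the mass of $\psi^2$ outside an $o(1)$-neighbourhood of $\gamma$ is therefore at most
\[
(2T+2)\sum_j\mathfrak f_j+o(1)\leq\frac{18\theta}{h_*}+o(1)\leq\eps+o(1).
\]

So any limit $\mu$ gives mass at least $1-\eps$ to $\pi^{-1}(\gamma)$. By Lemma \ref{l:wigner}, $\mu$ is reversible for $g$. An orbit not tangent to $\gamma$ spends zero time over $\gamma$, so this mass lies on the two orbits $\pm\dot\gamma$. Hence $\mu\geq(1-\eps)\delta_\gamma$.\qed

\subsection{Proof of Theorem \ref{t:generic}}
Take $h_*=\frac12h_{\rm top}(g_0)$, and let $a\leq a_0$ be small enough that $g_0\in\cG_a$. Let $f_1,f_2,\ldots\in C_c^\infty(T^*N)$ be nonnegative and uniformly dense among nonnegative continuous functions of compact support.

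Let $\mathcal E_k$ be the set of metrics for which each of $f_1,\dots,f_k$ has a time average within less than $1/k$ of its mean, in $L^2$ of Liouville measure. This set is open by Lemma \ref{l:flow}, and it contains $\cG_a$. Every metric in $\bigcap_k\mathcal E_k$ is ergodic. Simplicity of the first $k$ eigenvalues is an open condition, and is dense by (F5). This proves (1).

Let $\mathcal U_k$ be the interior of the set of metrics which have, for each of their reversible measures $\nu$, an eigenfunction with $\h<1/k$ and
\begin{equation}\label{e:target}
\re\mu_\psi(f_i)>(1-\eps)\nu(f_i)-1/k\qquad(i\leq k).
\end{equation}
Every metric in $\bigcap_k\mathcal U_k$ satisfies (2), so it suffices to show that $\mathcal U_k$ is dense.

Let $\mathcal O\subset\bG_a$ be a nonempty open set and let $g\in\mathcal O\cap\cG_a$. Call two measures close if their values on $f_1,\dots,f_k$ differ by less than $1/(4k)$. By (F1) and compactness, there are primitive closed geodesics $\gamma_1,\dots,\gamma_r$ such that every reversible measure of $g$ is close to some $\delta_{\gamma_l}$. By Lemma \ref{l:flow}, limits of reversible measures of metrics tending to $g$ are reversible for $g$. After shrinking $\mathcal O$, every reversible measure of every metric in $\mathcal O$ is thus close to some $\delta_{\gamma_l}$. By (F4) we may also assume that, for each metric in $\mathcal O\cap\cG_a$, the measure on the continuation of $\gamma_l$ is close to $\delta_{\gamma_l}$.

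Fix $l$ and a metric in $\mathcal O\cap\cG_a$. A primitive closed geodesic crosses itself only transversally. So Lemma \ref{l:position}, with $I=\mathbb T$ and $Q$ large, makes the continuation of $\gamma_l$ simple. Lemma \ref{l:glue} then gives it a neighbourhood of curvature $-1$. Both changes are arbitrarily small in $\bG_a$. Taking $K$ to be the whole unit bundle, we get an $h_*$-prepared triple by (F1) and (F2).

By Proposition \ref{p:main} and Lemma \ref{l:persist}, all metrics in an open dense subset of $\mathcal O$ therefore have an eigenfunction with $\h<1/k$ and
\[
\re\mu_\psi(f_i)>(1-\eps)\delta_{\gamma_l}(f_i)-1/(2k)\qquad(i\leq k).
\]
The intersection of these subsets over $l$ is nonempty and lies in $\mathcal U_k$.\qed

\subsection{Proof of Theorem \ref{t:example}}
To keep the second derivatives bounded, we apply Proposition \ref{p:main} in infinitely many disjoint open sets. The construction itself provides room for this.

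\begin{lem}\label{l:horseshoe}
There are $a>0$ and metrics $g_*\in\cG_a$, arbitrarily $C^1$-close to $g_0$, which have a compact invariant set $K$ with the following properties. The flow on $K$ is a suspension of the full shift on two symbols, $\pi$ is injective on $K$, and $\pi(K)$ has volume zero.
\end{lem}

\begin{proof}
Prepare a triple close to $g_0$ as above, and let $g_*$ be the metric \eqref{e:g3} for one large $L$. Use the coordinates $x_i/w_i$ on the slice $t=0$ of $\cT$. For $j\in\{0,1\}$ and $\boldsymbol\xi\in[-1,1]^m$, the trajectory of $V$ with label $\boldsymbol\xi$ in $\Omega_j$ gives the return
\[
\big(d^{-1}\Phi(j\Sigma+\xi_1),\,\xi_2,\dots,\xi_m\big)\longmapsto\big(\xi_1,\,d^{-1}\Phi(j\Sigma\pm\xi_m),\,\xi_2,\dots,\xi_{m-1}\big).
\]
The two maps $s\mapsto d^{-1}\Phi(j\Sigma+s)$ take $[-1,1]$ into itself, have Lipschitz constant at most $1/d$, and have disjoint images. Each sequence in $\{0,1\}^\Z$ is therefore the itinerary of exactly one point. The future determines its first coordinate, which lies in a null set, and the past determines the others.

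Along these trajectories $A_2\geq1$. So $\chi_1=1$ near them, and $V$ is a gradient of unit length there. The trajectories are thus geodesics. Let $K$ be the set of values of $V$ along them.
\end{proof}

Take such a metric with $\|g_*-g_0\|_{C^1}<\eps/2$. Let $Z=\pi(K)$, and let $\gamma$ be the closed geodesic coded by the constant sequence $1$. For $k\geq2$, let $K_k\subset K$ consist of the orbits coded by concatenations of the words
\[
0^k\,1\,w\,1,\qquad w\in\{10,11\}^{k^2}.
\]
Let $\gamma_k$ be the closed geodesic which repeats the word with $w=11\cdots1$. All these geodesics are simple, and $\delta_{\gamma_k}\to\delta_\gamma$. The sets $K_k$ are transitive and contain orbits homoclinic to $\gamma_k$. Their entropies exceed $2h_*$ for some $h_*>0$ independent of $k$. Decrease $a$ so that $0<a\leq a_0(\eps,h_*)$.

The word $10^k1$ occurs with bounded gaps in $K_k$, and never in the other sets. So $K_k$ is disjoint from the closure of their union, and this closure contains the orbit of $\gamma$. Since $\pi$ is injective on $K$, there are pairwise disjoint open sets $\cW_k\supset\pi(K_k)$ which avoid $\gamma$ and lie within $1/k$ of $Z$.

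We construct metrics $g^{(k)}\in\cG_a$, starting from $g^{(1)}=g_*$, with $g^{(k)}-g^{(k-1)}$ supported in $\cW_k$. Step $k$ has three parts.

First use Lemma \ref{l:glue} to give $\gamma_k$ a neighbourhood of curvature $-1$. By (F4), the continuation of $K_k$ lies over $\cW_k$, is transitive, and has entropy greater than $h_*$. It contains an orbit homoclinic to $\gamma_k$.

Next choose a short arc of this orbit which meets neither $\gamma_k$ nor the rest of the orbit, and shrink the hyperbolic neighbourhood to avoid it. The two ends of the orbit are rays with some parameters $u_\pm$. Replace $u_-$ by a very close vector which makes the pair generic. Follow the new ray back to the arc, join it there to the old orbit, and apply Lemma \ref{l:straighten}. The resulting geodesic stays uniformly close to the old one, so it belongs to the continuation of $K_k$. We now have an $h_*$-prepared triple.

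Finally apply Proposition \ref{p:main} with $\cW=\cW_k$ and $L$ large, and call the result $g^{(k)}$.

The difference $g^{(k)}-g^{(k-1)}$ is as small as we like in $\bG_a$, and is bounded in $C^2$ independently of $k$. By Lemma \ref{l:persist} there is a closed ball $\mathcal B_k\subset\mathcal E_k$ about $g^{(k)}$, of radius at most $2^{-k}$, with the following property. Each metric in $\mathcal B_k$ has an eigenfunction with $\h<1/k$ and $\|\psi\|_{L^2(N\setminus\cW_k)}<1/k$, which satisfies \eqref{e:target} for $\nu=\delta_{\gamma_k}$. We make each step and each ball so small that the balls are nested and lie within $\eps/2$ of $g_*$ in $C^1$.

Let $g\in\bG_a$ be the limit. The differences have disjoint supports, so the $g^{(k)}$ are bounded in $C^2$, and $g$ is of class $C^{1,1}$. It is smooth outside $Z$, where the family $(\cW_k)$ is locally finite. It agrees with $g_*$ to first order along $\gamma$, which is therefore still a geodesic. It lies in every $\mathcal E_k$, so Liouville measure is ergodic. Since it lies in every $\mathcal B_k$, it has a quantum limit supported over $Z$ and at least $(1-\eps)\delta_\gamma$.\qed

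\begin{thebibliography}{99}
\bibitem{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by the author and L. Hillairet, Ann. of Math. \textbf{171} (2010), 605--618.
\end{thebibliography}

\end{document}
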